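\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{organisation}{Organisation and notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
\renewcommand{\epsilon}{\varepsilon}
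\renewcommand{\phi}{\varphi}

\begin{document}

\title{Counting rings of large rank by discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large $n$ we prove an asymptotic formula for the
number of rings of rank $n$ with bounded non-zero discriminant, and for the
number of orders of bounded discriminant in all number fields of degree $n$
together. The main step is a bound for the number of orders in an \'etale
$\Qp$-algebra which is uniform in the algebra and improves with its
ramification.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{ring of rank $n$} is a commutative ring with identity whose additive
group is $\Z^n$. If its discriminant is non-zero, it is an order in an
\'etale $\Q$-algebra of degree $n$. Given a set $\cK$ of isomorphism classes
of such algebras, let
$$N_\cK(X):=\#\{\Lambda\mid \Q\otimes\Lambda\in\cK,\ |\disc\Lambda|\le X\},$$
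where the rings $\Lambda$ are counted up to isomorphism. The basic cases are
that $\cK$ consists of all number fields of degree $n$, or of all \'etale
algebras of degree $n$.

In small degrees rings can be parametrised by orbits of integral forms. In
this way the orders in cubic fields, in $S_4$-quartic fields and in quintic
fields have been counted; each of the three counts is asymptotic to a constant
times $X$ (see \cite{DH,Bh4,Bh5}). Atanasov, Kaplan, Krakoff and Menzel
\cite[\S1]{AKKM} ask how the number of orders in all fields of degree $n$
grows in general. To our knowledge no asymptotic formula has been published
for any $n\ge6$.

A natural approach is to count the orders in one field, by means of a subring
zeta function in the sense of \cite{GSS}, and then to sum over the fields. On
the first step see \cite{DW,Nak,KMT,Sulca,BS}. In particular, Kaplan, Marcinek
and Takloo-Bighash \cite{KMT} bound the number of orders in a fixed field of
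degree $n\ge6$ by $O(X^{n/4-7/12+\epsilon})$. Brakenhoff \cite{Br} constructed
large families of orders, from which Isham \cite{Ish} derived lower bounds.
The second step is a problem of a different kind. Even an exact formula for
each field says nothing about the sum, unless one controls its dependence on
the ramified primes. Brakenhoff's uniform bound \cite[Theorem~5.1]{Br} has
exponent $n-8/3$ in the index for $n\ge14$, almost six times the exponent of
his examples when $n$ is large.

In this paper we answer the question for all large $n$. Our approach resembles the
method by which Klopsch and Voll \cite{KV} counted the subalgebras of
$3$-dimensional $\Zp$-Lie algebras. They fix the relative position of a
lattice, so that closure under multiplication becomes a congruence in the
coordinates of a basis, and they measure its set of solutions. In their
setting one quadratic congruence remains, and Igusa's local zeta function
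gives the measure exactly. In ours there is a large system of congruences. We
fix a finer notion of relative position, and bound the measure by linearising
the system.

To state the results, put $m:=n-1$, let $k_0$ be the integer nearest to
$\sqrt2\,m$, and set
$$d:=k_0-m,\qquad r:=m-d,\qquad \alpha:=\frac{rd+1}{k_0},\qquad
\beta:=\frac{rd}{k_0}.$$
Both $\alpha$ and $\beta$ are $(3-2\sqrt2)m+O(1/m)$. For an order $\Lambda$ in
an \'etale $\Qp$-algebra write $\kappa(\Lambda):=\frac12v_p(\disc\Lambda)$.
For an \'etale $\Q$-algebra $K$, of discriminant $D_K$, put
$$Z_{K,p}(s):=\sum_{\Lambda}p^{-s\kappa(\Lambda)},$$
the sum being over the orders in $\Qp\otimes K$.

\begin{theorem}\label{main}
Let $n\ge10^8$. For every set $\cK$ of isomorphism classes of \'etale
$\Q$-algebras of degree $n$,
$$N_\cK(X)=\Big(\sum_{K\in\cK}C_K\Big)X^{\alpha/2}
+O\big(X^{\alpha/2-1/(4n^2)}\big),$$
with an implied constant depending only on $n$. Here
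$$C_K:=\frac{1}{(rd+1)|\Aut K|}\prod_p(1-p^{-1})Z_{K,p}(\alpha)$$
is positive, and the sum of $C_K$ over all $K$ converges.
\end{theorem}

The summation over $K$ is made possible by the factor $p^{-\theta f}$ in the
following local estimate.

\begin{theorem}\label{local}
Let $n\ge10^4$ and $\theta:=n/40000$. There is a constant $C$, depending only
on $n$, with the following property. Let $p$ be a prime, and let $A$ be an
\'etale $\Qp$-algebra of degree $n$ whose maximal order has discriminant of
valuation $f$. Then, for every $\kappa\ge0$, the number of orders $\Lambda$ in
$A$ with $\kappa(\Lambda)=\kappa$ is at most
$$C(1+\kappa)^C\,p^{\beta\kappa-\theta f}.$$
\end{theorem}

In degrees $3$ and $5$ a positive proportion of all orders are maximal, and
any one field contains a proportion zero of them. In large degree the orders
are concentrated in the fields of small discriminant.

\begin{corollary}\label{cor1}
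Let $n\ge10^8$, and arrange the orders in number fields of degree $n$ by
absolute discriminant. Each field contains a positive proportion of them, and
those in fields with $|D_K|>Y$ have density $O(Y^{-n/10^5})$. In particular,
every Galois group that occurs at all occurs with positive density.
\end{corollary}

We also obtain the best possible exponent for a single discriminant.

\begin{corollary}\label{cor2}
Let $n\ge10^8$ and $\epsilon>0$. There are $O_\epsilon(|D|^{\beta/2+\epsilon})$
isomorphism classes of rings of rank $n$ and discriminant $D\ne0$. The exponent
$\beta/2$ cannot be lowered.
\end{corollary}

\noindent Some comments on these results and their proofs are in order.

\smallskip\noindent 1. We have not optimised the threshold $10^8$, and we do
not settle the degrees $6\le n<10^8$. Some restriction is necessary. For
$n\le12$ one has $\alpha<2$, whereas the algebras $\Q(\sqrt D)\times\Q^{n-2}$
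alone contain $\gg X$ rings.

\smallskip\noindent 2. The maximal order shows that Theorem~\ref{local} fails
for $\theta>\beta/2$. Thus $\theta$ has the correct order of magnitude. Since
it is linear in $n$, we need only an upper bound $X^{o(n)}$ for the number of
fields. The first such bound is due to Ellenberg and Venkatesh \cite{EV}; we
use that of Lemke Oliver and Thorne \cite{LOT}.

\smallskip\noindent 3. The main term comes from Brakenhoff's orders, which lie
between $\Zp+p^2R$ and $\Zp+pR$ for a maximal order $R$. In the language of
\cite{KV}, they belong to the homothety classes adjacent to that of $R/\Zp$,
where a single multiplication by $p$ makes the congruences vacuous.

\smallskip\noindent 4. Several of our tools are borrowed. Lemma~\ref{volume} is
a standard combination of B\'ezout's theorem with a change of variables.
Splitting a set of points into halves and multiplying functions that vanish on
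them goes back to Castelnuovo. Averaging over orderings is familiar from Han's
inequality. Step~1 in the proof of Proposition~\ref{ramified} adapts arguments
on the maximisation of submodular functions \cite{FMV,CVZ}.

\begin{organisation}
Section~\ref{prelim} reduces the counting of orders to a linear problem. In
Section~\ref{sec:local} we prove Theorem~\ref{local} and find the dominant term
at unramified primes. Theorem~\ref{main} and the corollaries follow in
Section~\ref{sec:global}.

Orders always contain $1$. Implied constants depend only on $n$, unless a
subscript indicates otherwise. We write $x_+$ for $\max\{x,0\}$, $\E$ for
expectation, and $S\cup i$ for $S\cup\{i\}$. The valuation $v$ on
$\overline{\Q}_p$ satisfies $v(p)=1$, and the Haar measure $\vol$ gives
$\Zp^N$ volume $1$.
\end{organisation}

\section{Preliminaries on orders and $p$-adic volumes}\label{prelim}

\subsection{The profile of an order}
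Let $E$ be a finite extension of $\Qp$ with valuation ring $\fO$. Put
$\fp_e:=\{x\in E\mid v(x)\ge e\}$, and normalise lengths of $\fO$-modules by
$\len(\fO/x\fO)=v(x)$. Let $\Omega$ be a set of size $n$, and let
$L\subseteq\fO^\Omega$ be an order, that is, an $\fO$-subalgebra of finite
index.

For $S\subseteq\Omega$ let $I_S$ be the ideal of elements of $L$ vanishing on
$S$. Let $\delta(S)$ be the colength of the projection of $L$ in $\fO^S$.
Equivalently, $\delta(S)$ is the least valuation of a minor
$\det_S(x_1,\dots,x_{|S|})$, formed from the $S$-coordinates of elements of
$L$. We call $\delta$ the \emph{profile} of $L$. For $i\notin S$ set
$$e(i\,|\,S):=\min\{v(x_i)\mid x\in I_S\}=\delta(S\cup i)-\delta(S).$$
As $1\in L$ and $I_SI_{S'}\subseteq I_{S\cup S'}\subseteq I_S$, we have
$e(i\,|\,\varnothing)=0$ and
\begin{equation}\label{basic}
e(i\,|\,S)\le e(i\,|\,S\cup S')\le e(i\,|\,S)+e(i\,|\,S').
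\end{equation}

For $0\le a\le m$ let $\epsilon_a(i)$ be the mean of $e(i\,|\,S)$ over the
$a$-subsets $S$ of $\Omega\setminus i$, and let $\epsilon_a$ be the mean of
$\epsilon_a(i)$ over $i$. Then $\epsilon_0=0$, and
$$\Delta_b:=\epsilon_{b+1}-\epsilon_b\ge0\qquad(0\le b<m).$$
The mean of $\delta$ over the $(a+1)$-subsets of $\Omega$ is
$\epsilon_1+\dots+\epsilon_a$. In particular,
\begin{equation}\label{kappa}
\kappa(L):=\delta(\Omega)=\sum_{a=1}^m\epsilon_a=\sum_{b=0}^{m-1}(m-b)\Delta_b.
\end{equation}

Now let $A$ be an \'etale $\Qp$-algebra of degree $n$, with maximal order $R$.
We take $E$ to be its splitting field, so that $[E:\Qp]\le n!$, and
$\Omega:=\Hom(A,E)$. An order $\Lambda$ in $A$ gives the order
$L=\fO\otimes\Lambda$ in $\fO^\Omega$, with $\kappa(L)=\kappa(\Lambda)$. Its
profile is invariant under the Galois action on $\Omega$.

\subsection{Linearising the congruences}
Let $\cT(L)$ be the module of $\fO$-linear maps $\xi\colon L\to E^\Omega$ such
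that
\begin{equation}\label{T1}\tag{DER}
\xi(xy)-x\,\xi(y)-y\,\xi(x)\in L\qquad\text{for all }x,y\in L,
\end{equation}
and such that, for all $S\subseteq\Omega$ and $x_1,\dots,x_{|S|}\in L$,
\begin{equation}\label{T2}\tag{MIN}
\frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=0}
{\det}_S\big(x_1+\tau\xi(x_1),\dots,x_{|S|}+\tau\xi(x_{|S|})\big)
\in\fp_{\delta(S)}.
\end{equation}
It contains the module $\End(L)$ of $\fO$-linear endomorphisms of $L$. By
\eqref{T2} for $|S|=1$, it is contained in $\Hom(L,\fO^\Omega)$. We define
$$\ell(L):=\len\big(\cT(L)/\End(L)\big),\qquad
\ell(\Lambda):=\ell(\fO\otimes\Lambda).$$

\begin{lemma}\label{volume}
Let $F\colon\Qp^N\to\Qp^M$ be a polynomial map of degree at most $D$, and let
$Z\subseteq\Zp^N$ be open with $F(Z)\subseteq\Zp^M$. Suppose that
$\vol\{h\mid \mathrm dF_x(h)\in\Zp^M\}\le V$ for all $x\in Z$. Then
$\vol Z\le\binom MND^NV$.
\end{lemma}

\begin{proof}
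The volume in the hypothesis is the reciprocal of the largest absolute value of
an $N\times N$ minor of $\mathrm dF_x$. Hence $Z$ is covered by the sets $Z_J$,
indexed by the choices $F_J$ of $N$ components of $F$, on which
$|\det\mathrm dF_J|_p\ge V^{-1}$. By B\'ezout's theorem the map
$F_J\colon Z_J\to\Zp^N$ is at most $D^N$-to-one. The change of variables
formula gives $V^{-1}\vol Z_J\le D^N$.
\end{proof}

\begin{proposition}\label{count}
There is a constant $C$, depending only on $n$, such that every \'etale
$\Qp$-algebra of degree $n$ has at most $C(1+\kappa)^Cp^{\ell}$ orders
$\Lambda$ with $\kappa(\Lambda)=\kappa$ and $\ell(\Lambda)\le\ell$.
\end{proposition}

\begin{proof}
There are at most $(1+n!\,\kappa)^{2^n}$ possible profiles, so we may fix the
profile $\delta$. The orders in question all have the same index $p^k$ in $R$.
Let $Z\subseteq R^n\cong\Zp^{n^2}$ be the set of their bases
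$g=(g_1,\dots,g_n)$. Each order contributes
$\vol(\GL_n(\Zp))\,p^{-nk}\ge p^{-nk}/4$ to $\vol Z$.

Choose $\pi_S\in\fO$ of valuation $\delta(S)$. Let $F(g)$ consist of the
following polynomials:
\begin{enumerate}
\item[(a)] all $\pi_S^{-1}\det_S(g_{a_1},\dots,g_{a_{|S|}})$;
\item[(b)] all $\pi_\Omega^{-1}\det_\Omega(g_1,\dots,g_{c-1},g_ag_b,g_{c+1},
\dots,g_n)$.
\end{enumerate}
They are integral on $Z$. Using a $\Zp$-basis of $\fO$ we regard $F$ as a map
to $\Qp^M$. Both $M$ and the degree of $F$ are bounded in terms of $n$.

Let $g\in Z$ be a basis of $\Lambda$, and suppose that $\mathrm dF_g(h)$ is
integral. Define $\xi$ by $\xi(g_a)=h_a$. Condition \eqref{T2} follows from (a)
by multilinearity. By Cramer's rule, the structure constants in
$g_ag_b=\sum_c\lambda_{ab}^cg_c$ are the quotients of the polynomials (b) by
$\pi_\Omega^{-1}\det_\Omega(g)$, whose value at $g$ is a unit. So their
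derivatives in the direction $h$ are integral, and differentiating the
displayed relation gives \eqref{T1}. Thus $\xi\in\cT(\fO\otimes\Lambda)$.

It follows that the vectors $h$ lie in a lattice containing $\Lambda^n$ with
index at most $p^\ell$. We conclude by Lemma~\ref{volume}, with
$V=p^{\ell-nk}$.
\end{proof}

\section{Proof of the local estimate}\label{sec:local}

\subsection{Averaging over orderings}
For $a\ge1$ put $a':=\lceil(a+1)/2\rceil$ and $a'':=\lfloor(a+1)/2\rfloor$.

\begin{proposition}\label{average}
Let $h_j\in[0,j-1]$ be real numbers, for $1\le j\le m$, and put
$c_{aj}:=\min\{1,(h_j-a+1)_+\}$. Every order $L\subseteq\fO^\Omega$ satisfies
$$\ell(L)\le\sum_{1\le a<j\le m}
\Big((\epsilon_j-\epsilon_a)-c_{aj}(\epsilon_j-\epsilon_{a'}-\epsilon_{a''})\Big).$$
In particular, $\ell(L)\le m\,\kappa(L)$.
\end{proposition}

\begin{proof}
Choose an ordering $i_0,\dots,i_m$ of $\Omega$, and put
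$S_j:=\{i_0,\dots,i_{j-1}\}$. Let $\cT_j$ consist of the $\xi\in\cT(L)$ whose
values vanish on $S_j$. Thus $\cT_0=\cT(L)$ and $\cT_{m+1}=0$.

Fix $j$, and write $i:=i_j$ and $e_a:=e(i\,|\,S_a)$ for $0\le a\le j$. To
$\xi\in\cT_j$ we attach the map
$$\partial\colon L\to E/\fp_{e_j},\qquad x\mapsto\xi(x)_i.$$
Let $\cD_j$ be the module of all these maps. Choose $y\in I_{S_j}$ with
$v(y_i)=e_j$. If $\partial=0$, then $x\mapsto(\xi(x)_i/y_i)\,y$ lies in
$\End(L)$, and subtracting it from $\xi$ gives an element of $\cT_{j+1}$. Hence
$(\cT_j+\End(L))/(\cT_{j+1}+\End(L))$ is a quotient of $\cD_j$, and
\begin{equation}\label{sumD}
\ell(L)\le\sum_{j=0}^m\len\cD_j.
\end{equation}

Put $J_a:=I_{S_a\cup i}$, so that $L=\fO\cdot1\oplus J_0$. We claim that every
$\partial\in\cD_j$ satisfies
\begin{equation}\label{partial}
\partial(1)=0,\qquad\partial(J_0^2)=0,\qquad
\partial(I_{S_a})\subseteq\fp_{e_a}/\fp_{e_j}\quad(0\le a\le j).
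\end{equation}
The element in \eqref{T1} lies in $I_{S_j}$, so its $i$-th coordinate lies in
$\fp_{e_j}$. This gives the first two assertions. For the third, let
$y\in I_{S_a}$, and choose $x_1,\dots,x_a\in L$ whose $S_a$-minor has valuation
$\delta(S_a)$. Apply \eqref{T2} to $S_a\cup i$ and $x_1,\dots,x_a,y$. Only the
column $i$ is deformed, so the derivative is
$\pm\det_{S_a}(x_1,\dots,x_a)\,\xi(y)_i$. Thus $v(\xi(y)_i)\ge e_a$, as claimed.
In particular $\cD_0=0$.

Now let $j\ge1$, and let $h$ be an integer with $0\le h\le j-1$. We bound the
image and the kernel of the restriction of $\cD_j$ to $J_h$.

\smallskip\noindent\emph{The image.}
Consider all linear maps $I_{S_h}\to E/\fp_{e_j}$ that satisfy the last
condition of \eqref{partial} for $h\le a\le j$. Each quotient
$I_{S_a}/I_{S_{a+1}}$ is free of rank one, so these maps form a module of
length at most $\sum_{a=h}^{j-1}(e_j-e_a)$. The multiples of $y\mapsto y_i$
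form a submodule of length $e_j-e_h$, and they vanish on $J_h$. Hence the image
has length at most
\begin{equation}\label{image}
\sum_{a=h+1}^{j-1}(e_j-e_a).
\end{equation}

\noindent\emph{The kernel.}
By \eqref{partial} its length is at most that of $J_0/(J_0^2+J_h)$. Let
$1\le a\le h$. The coordinate $i_{a-1}$ identifies $J_{a-1}/J_a$ with $\fp_e$,
where $e=e(i_{a-1}\,|\,S_{a-1}\cup i)$. Let $P_a$ consist of the first $a'-1$
elements of $S_{a-1}$, and $Q_a$ of the other $a''-1$. Then
$I_{P_a\cup i}\,I_{Q_a\cup i}\subseteq J_{a-1}\cap J_0^2$. Hence the kernel has
length at most
\begin{equation}\label{kernel}
\sum_{a=1}^h\big(e(i_{a-1}\,|\,P_a\cup i)+e(i_{a-1}\,|\,Q_a\cup i)
-e(i_{a-1}\,|\,S_{a-1}\cup i)\big).
\end{equation}

We now choose the ordering uniformly at random. By \eqref{image} and
\eqref{kernel},
$$\E\len\cD_j\le\sum_{a=1}^h(\epsilon_{a'}+\epsilon_{a''}-\epsilon_a)
+\sum_{a=h+1}^{j-1}(\epsilon_j-\epsilon_a).$$
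Interpolate linearly between $h=\lfloor h_j\rfloor$ and $h=\lceil h_j\rceil$,
and use \eqref{sumD}. This proves the inequality. The last assertion is the
case where all $h_j$ are $0$.
\end{proof}

\subsection{A linear inequality}
Put $c_0:=3-2\sqrt2$. Since $|k_0-\sqrt2\,m|<1/2$ and $k_0^2\pm k_0$ is even,
\begin{equation}\label{k0}
k_0^2-k_0+2\le2m^2\le k_0^2+k_0.
\end{equation}
Moreover,
\begin{equation}\label{beta}
\beta=3m-k_0-\frac{2m^2}{k_0}=c_0m-\frac{(k_0-\sqrt2\,m)^2}{k_0}.
\end{equation}

\begin{proposition}\label{linear}
Let $m\ge1000$ and $\beta\le\lambda\le\alpha$. There are numbers $G(b)\ge0$
such that every order $L\subseteq\fO^\Omega$ satisfies
$$\ell(L)\le\lambda\,\kappa(L)-(\lambda k_0-rd)\,\epsilon_1
-\sum_{b=1}^{m-1}G(b)\Delta_b.$$
Furthermore, $G(b)>0$ for $1\le b<m/2$, and $G(b)\ge bm/20$ for
$1\le b\le2m/5$.
\end{proposition}

\begin{proof}
By \eqref{beta} we have $|\lambda-c_0m|\le10^{-3}$. Put
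$\mu:=\lambda k_0-rd\in[0,1]$. Then
$m+\lambda-2r=(k_0^2-2m^2+\mu)/k_0$, so $|m+\lambda-2r|\le1$ by \eqref{k0}. The
quadratic function $\phi(b):=(b-\lambda)(m-b)$ therefore takes its maximum over
the integers at $r$, and
\begin{equation}\label{phi}
4\big(\phi(r)-\phi(b)\big)\ge(m+\lambda-2b)^2-1.
\end{equation}

We apply Proposition~\ref{average} with $h_j:=(2j-1-m-\lambda)_+$. This equals
$0$ for $j\le r$ and $\phi(j-1)-\phi(j)$ for $j>r$, and it is at most $j-1$.
Note that $\sum_ac_{aj}=h_j$. Substituting $\epsilon_a=\sum_{b<a}\Delta_b$ and
using \eqref{kappa}, we obtain
$$\ell(L)\le\lambda\,\kappa(L)-\sum_{b=0}^{m-1}G(b)\Delta_b,\qquad
G(b):=\phi(\max\{b,r\})-\phi(b)-Q(b),$$
where
$$Q(b):=\sum_{a'>b}c_{aj}+\sum_{a''>b}c_{aj}.$$
For $b=0$ we have $Q(0)=2\phi(r)$, and so $G(0)=\lambda m-\phi(r)=\mu$.

Let $b\ge1$, and put $y:=m-\lambda-2b$ and $z:=m+\lambda-2b$. The conditions
$a'>b$ and $a''>b$ mean $a\ge2b$ and $a\ge2b+1$, respectively. Hence
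$$Q(b)=\sum_j\big((h_j-2b+1)_++(h_j-2b)_+\big)=\sum_{l\ge0}(y-l)_+.$$

\noindent\emph{Case $y\le0$.}
Here $b>2m/5$ and $Q(b)=0$, so $G(b)\ge0$. If $b<m/2$, then $b<r$ and
$z>\lambda$, so that $G(b)>0$ by \eqref{phi}.

\smallskip\noindent\emph{Case $y>0$.}
Here $b<r$ and $Q(b)\le\frac12(y+\frac12)^2$. By \eqref{phi},
$$4G(b)+1\ge\big(z-\sqrt2\,(y+\tfrac12)\big)\big(z+\sqrt2\,(y+\tfrac12)\big).$$
The first factor equals
$$(1+\sqrt2)(\lambda-c_0m)+2(\sqrt2-1)b-\tfrac12\sqrt2\ \ge\ 0.828\,b-0.71.$$
If $b\le m/10$, the two factors are at least $0.118\,b$ and $1.85\,m$. If
$b>m/10$, they are at least $0.82\,b$ and $2\lambda\ge m/3$. In both cases
$4G(b)\ge0.21\,bm-1\ge bm/5$.
\end{proof}

\subsection{The effect of ramification}
We now show that ramification forces the numbers $\Delta_b$ away from zero.
Assume that $p>n$, so that $A$ is tamely ramified. Let $E_0$ be the maximal
unramified subfield of $E$, with valuation ring $\fO_0$. By an \emph{orbit} we
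mean an orbit $O$ of the inertia group $\operatorname{Gal}(E/E_0)$ on $\Omega$.
Then
$$f=v(\disc R)=\sum_O(|O|-1).$$

The \emph{weights} $w_1\le w_2\le\cdots$ of a matrix over $\overline{\Q}_p$ are
the valuations of its non-zero elementary divisors. Thus $w_1+\dots+w_a$ is the
least valuation of an $a\times a$ minor. By the interlacing inequalities
\cite{Th}, deleting one row lowers the number of weights below any given bound
by $0$ or $1$.

\begin{lemma}\label{classes}
Let $W$ be a union of orbits, and let $\pi_O\in\overline{\Q}_p^{\,*}$ have
valuation $u_O$ for each orbit $O\subseteq W$. Let $x_1,\dots,x_N$ be elements
of $E_0\otimes A$. Form the matrix whose rows are their $W$-coordinates, and
divide the columns in $O$ by $\pi_O$. Then there is an injection from the
weights of this matrix to the pairs $(O,l)$, with $O\subseteq W$ and
$0\le l<|O|$, such that a weight sent to $(O,l)$ lies in $l/|O|-u_O+\Z$.
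\end{lemma}

\begin{proof}
The algebra $E_0\otimes A$ is the product of totally and tamely ramified
extensions $E_0(\varpi_O)$ of degree $|O|$, where $\varpi_O$ is a uniformiser.
The conjugates of $\varpi_O$ are obtained from one of them by multiplying it by
units with distinct residues. The Vandermonde matrix of these units is integral
with unit determinant.

Expand the components of the $x_a$ in the bases $(\varpi_O^l)_l$, and remove
the Vandermonde factors. We are left with a matrix having the same weights,
whose columns are indexed by the pairs $(O,l)$. The column $(O,l)$ is a vector
over $E_0$ multiplied by a scalar of valuation $l/|O|-u_O$.

Choose an entry of least valuation. This valuation is $w_1$, and it lies in the
class attached to its column. Clear the rest of that column by row operations,
which have coefficients in $\fO_0$. Deleting the row and the column of the
chosen entry leaves a matrix of the same shape with weights $w_2,w_3,\dots$.
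The lemma follows by induction.
\end{proof}

\begin{proposition}\label{ramified}
Let $p>n\ge10^4$ and $t:=\lfloor2m/5\rfloor$. For every order $\Lambda$ in $A$,
$$\sum_{b=1}^tb\,\Delta_b\ge\frac{f}{1600}.$$
\end{proposition}

\begin{proof}
Put $u_i:=\epsilon_t(i)$. These rational numbers are constant on orbits. For
$o\in\Omega$ and $S\subseteq\Omega\setminus o$ define
$$g_o(S):=\sum_{i\in S}u_i-\delta(S\cup o),\qquad M_o:=\max_Sg_o(S).$$
We choose $o$ uniformly at random, and bound $\E M_o$ from both sides.

\medskip\noindent\emph{Step 1: $\E M_o\le\frac52\sum_{b=1}^tb\,\Delta_b$.}
Fix $o$. For $i\ne o$ let $u_i'$ be the mean of $e(i\,|\,S\cup o)$ over the
$t$-subsets $S$ of $\Omega\setminus\{i,o\}$. A uniform $t$-subset of
$\Omega\setminus i$ can be coupled so as to lie in such a set $S\cup o$. Hence
$u_i'\ge u_i$ by \eqref{basic}. Define $g'$ like $g_o$, with $u_i'$ in place of
$u_i$. Then $g'\ge g_o$ and $g'(\varnothing)=0$. The increment
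$g'(S\cup i)-g'(S)=u_i'-e(i\,|\,S\cup o)$ decreases as $S$ grows.

Let $T$ be a uniform $(t+1)$-subset of $\Omega\setminus o$, and fix
$S\subseteq\Omega\setminus o$. Build up $S$ and $T\cap S$ one element at a
time, in the same order. Each $i\in S$ lies in $T$ with probability $(t+1)/m$,
and its increment in $T\cap S$ is then at least its increment in $S$. So
$$\E\,g'(T\cap S)\ge\frac{t+1}m\,g'(S).$$
On the other hand,
$$g'(T)-g'(T\cap S)\ge\sum_{i\in T\setminus S}
\big(u_i'-e(i\,|\,(T\setminus i)\cup o)\big),$$
and the right-hand side has mean zero by the definition of $u_i'$. Therefore
$M_o\le\frac m{t+1}\E\,g'(T)$, where $m/(t+1)\le5/2$. Averaged over $o$, the
quantity $\E\,g'(T)$ becomes
$$(t+1)\epsilon_{t+1}-(\epsilon_1+\dots+\epsilon_{t+1})=\sum_{b=1}^tb\,\Delta_b.$$

\medskip\noindent\emph{Step 2: $\E M_o\ge f/640$.}
Let $U$ be a uniform $t$-subset of $\Omega\setminus o$. Averaging over both $o$
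and $U$, we have
\begin{equation}\label{positive}
\E\,g_o(U)=t\epsilon_t-(\epsilon_1+\dots+\epsilon_t)\ge0.
\end{equation}
Let $W$ be the union of the orbits meeting $U$, and $\omega$ the number of
these orbits. Form the matrix of Lemma~\ref{classes}, with $u_O=u_i$ for
$i\in O$, from a basis of the ideal $I_{\{o\}}$ of $\fO\otimes\Lambda$. Its
minors in the columns $S\subseteq W\setminus o$ have least valuation $-g_o(S)$.
So its weights satisfy
$$w_1+\dots+w_t\le-g_o(U),\qquad\sum_a(-w_a)_+\le M_o,$$
and consequently
\begin{equation}\label{absolute}
|w_1|+\dots+|w_t|\le2M_o-g_o(U).
\end{equation}

We count the weights in the open interval $(-\frac1{24},\frac1{24})$. For each
orbit $O$, this interval meets at most $\lceil|O|/12\rceil\le1+(|O|-1)/12$ of
the classes $l/|O|-u_O+\Z$. Suppose first that $o$ is fixed by inertia. Then
$I_{\{o\}}$ has a basis in $E_0\otimes A$, and Lemma~\ref{classes} shows that
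at most $\omega+f/12$ weights lie in the interval. Suppose next that $o$ is
moved by inertia. Adjoining the row belonging to $1$ gives the matrix of a
basis of $\fO\otimes\Lambda$. Its weights do not depend on the basis, so
Lemma~\ref{classes} applies to them. By interlacing, at most $\omega+f/12+1$ of
the $w_a$ lie in the interval. This second case has probability at most $2f/n$.

Finally,
$$t-\omega=\sum_O(|U\cap O|-1)_+\ge\sum_O\frac{|U\cap O|\,(|U\cap O|-1)}{|O|}.$$
The last sum has mean $f\,t(t-1)/(n(n-1))\ge0.159f$. Taking expectations in
\eqref{absolute} and using \eqref{positive}, we find that
$$2\,\E M_o\ge\frac1{24}\Big(0.159-\frac1{12}-\frac2n\Big)f\ge\frac f{320}.$$
The two steps together prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Apply Proposition~\ref{linear} with $\lambda=\beta$. For $p>n$,
Proposition~\ref{ramified} yields
$$\ell(\Lambda)\le\beta\kappa-\frac m{20}\cdot\frac f{1600}
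\le\beta\kappa-\theta f.$$
For $p\le n$ we still have $\ell(\Lambda)\le\beta\kappa$, and $p^{\theta f}$ is
bounded in terms of $n$. In both cases Proposition~\ref{count} completes the
proof.
\end{proof}

\subsection{Unramified algebras}
If $f=0$, an order $\Lambda$ has index $p^{\kappa(\Lambda)}$ in $R$. We isolate
the orders responsible for the main term.

\begin{proposition}\label{unramified}
Let $n\ge10^4$, $f=0$ and $1\le k\le k_0$. The number of orders of index $p^k$
in $R$ is $O(p^{\alpha k-1-1/k_0})$ if $k<k_0$, and
$p^{rd}+O(p^{\alpha k-1-1/k_0})$ if $k=k_0$. In either case only
$O(p^{\alpha k-1-1/k_0})$ of them are stable under a given non-trivial
automorphism of $A$.
\end{proposition}

\begin{proof}
Here $E$ is unramified and $\fO\otimes R=\fO^\Omega$. Call $\Lambda$
\emph{special} if
$$\Zp+p^2R\subseteq\Lambda\subseteq\Zp+pR.$$
We first show that an order of index $p^k$ which is not special satisfies
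\begin{equation}\label{strict}
\ell(\Lambda)<\alpha k-1.
\end{equation}
The image of $L=\fO\otimes\Lambda$ in $(\fO/p\fO)^\Omega$ consists of the
functions that are constant on the blocks $B_\nu$ of a partition of $\Omega$.
Idempotents lift, so $L=\prod L_\nu$ with
$L_\nu\subseteq\fO+p\,\fO^{B_\nu}$.

\smallskip\noindent\emph{Case of several blocks.}
Let $\xi\in\cT(L)$, and let $x\in L$ be idempotent. By \eqref{T1} we have
$(1-2x)\xi(x)\in L$, and so $\xi(x)\in L$. Hence $\xi$ commutes with
multiplication by $x$ modulo $L$. Thus $\xi$ is congruent modulo $\End(L)$ to
the sum of its diagonal blocks, which lie in the modules $\cT(L_\nu)$. It
follows that $\ell(L)\le\sum\ell(L_\nu)$, while $k=\sum\kappa(L_\nu)$.

If $|B_\nu|\le1000$, then $\ell(L_\nu)\le1000\,\kappa(L_\nu)$ by
Proposition~\ref{average}. Otherwise Proposition~\ref{linear} and \eqref{beta},
applied in degree $|B_\nu|\le n-1$, give
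$\ell(L_\nu)\le c_0(m-1)\kappa(L_\nu)$. Hence
$\ell(L)\le(\beta-\frac1{10})k$, which implies \eqref{strict} for $k\ge10$. If
$k<10$, then $|B_\nu|\le\kappa(L_\nu)+1\le10$ for all $\nu$. So
$\ell(L)\le9k$, and \eqref{strict} holds again.

\smallskip\noindent\emph{Case of one block.}
Here $e(i\,|\,S)\ge1$ for all $S\ne\varnothing$. Suppose that \eqref{strict}
fails. Proposition~\ref{linear} with $\lambda=\alpha$ then forces
$\epsilon_1=1$ and $\Delta_b=0$ for $1\le b<m/2$. Therefore $e(i\,|\,S)=1$
whenever $1\le|S|\le\lceil m/2\rceil$. By \eqref{basic} we get
$e(i\,|\,\Omega\setminus i)\le2$ for all $i$, that is,
$p^2\fO^\Omega\subseteq L$. So $\Lambda$ is special.

\smallskip
This proves \eqref{strict}. As $\ell(\Lambda)\in\Z$ and $k_0\alpha\in\Z$, the
two sides of \eqref{strict} differ by at least $1/k_0$. By
Proposition~\ref{count}, the orders which are not special fall within the error
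term.

Every lattice between $\Zp+p^2R$ and $\Zp+pR$ is an order. The special orders
of index $p^k$ thus correspond to the subspaces of codimension $k-m$ in
$V:=R/(\Zp+pR)\cong\Fp^m$. There are none for $k<m$, and otherwise there are
$p^{(k-m)(2m-k)}(1+O(p^{-1}))$. Now
$$\alpha k-1-(k-m)(2m-k)=(k-k_0)\Big(k-\frac{2m^2-1}{k_0}\Big).$$
This vanishes for $k=k_0$. For $k<k_0$ it is positive by \eqref{k0}, and hence
at least $1/k_0$. The first assertion follows.

A non-trivial automorphism of $A$ permutes the coordinates of
$\overline{\mathbb F}_p\otimes R=\overline{\mathbb F}_p^{\,\Omega}$
non-trivially. As $n\ge3$, it does not act on $V$ as a scalar. So, in each
standard affine chart of the Grassmannian of subspaces of codimension $d$, the
stable subspaces satisfy a non-zero equation of degree at most $2$. There are
therefore $O(p^{rd-1})$ of them, which gives the second assertion.
\end{proof}

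\section{Proof of the main result}\label{sec:global}

Let $n\ge10^8$. Lemke Oliver and Thorne \cite[Theorem~1.1]{LOT} proved that,
for $N\ge6$, there are $O_N(X^{1.564(\log N)^2})$ number fields of degree $N$
and absolute discriminant at most $X$. For $N\le5$ Schmidt's bound
$O(X^{(N+2)/4})$ suffices \cite{Sch}. An \'etale algebra of degree $n$ is a
product of at most $n$ fields, and its discriminant is the product of theirs.
Hence
\begin{equation}\label{fields}
\sum_K|D_K|^{-y}<\infty\qquad\text{for }y>1.564(\log n)^2,
\end{equation}
where $K$ runs over all \'etale $\Q$-algebras of degree $n$. Our assumption on
$n$ ensures that $y=\theta-1-n/10^5$ is admissible.

Put $\sigma:=\alpha-1/(2n^2)$. Since $k_0(k_0+1)<2n^2$, we have $\sigma>\beta$.
For a series $H(s)=\sum h_\nu\nu^{-s}$, where $\nu$ runs over the square roots
of the positive integers, put $\|H\|:=\sum|h_\nu|\nu^{-\sigma}$. This norm is
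submultiplicative.

\subsection{The Euler products}
An order in $K$ is determined by its completions, and these can be prescribed
arbitrarily, provided that almost all are maximal. Thus
$$Z_K(s):=\sum_{\Lambda\subset K}|\disc\Lambda|^{-s/2}=\prod_pZ_{K,p}(s).$$
With $x_p:=p^{rd-k_0s}$ we write
$$Z_K(s)=\zeta(k_0s-rd)\,H_K(s),\qquad H_K(s):=\prod_p(1-x_p)Z_{K,p}(s).$$
For $\psi\in\Aut K$ let $Z_K^\psi(s)$ be the part of $Z_K(s)$ that comes from
the $\psi$-stable orders. It is again an Euler product.

\begin{lemma}\label{norms}
We have $\|H_K\|\ll|D_K|^{1-\theta}$, and $\|Z_K^\psi\|\ll|D_K|^{1-\theta}$ for
$\psi\ne1$.
\end{lemma}

\begin{proof}
Let $p\nmid D_K$, and write $Z_{K,p}=1+x_p+Y_p$. By
Proposition~\ref{unramified}, the indices $p^k$ with $k\le k_0$ contribute
$O(p^{-1-1/k_0+k_0/(2n^2)})$ to $\|Y_p\|$. By Theorem~\ref{local}, the others
contribute
$$\ll\sum_{k>k_0}(1+k)^Cp^{-(\sigma-\beta)k}\ll p^{-(k_0+1)(1/k_0-1/(2n^2))}.$$
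Both exponents are less than $-1$, because $k_0(k_0+1)<2n^2$. Also
$\|x_p\|\le p^{-2/3}$. So there is $\eta>0$, depending only on $n$, such that
$$\|(1-x_p)Z_{K,p}-1\|=\|(1-x_p)Y_p-x_p^2\|\ll p^{-1-\eta}.$$
For $\psi\ne1$, the last assertion of Proposition~\ref{unramified} shows in the
same way that the factor of $Z_K^\psi$ at $p$ has norm $1+O(p^{-1-\eta})$. The
product over all $p\nmid D_K$ is therefore bounded in both cases.

If $p\mid D_K$, Theorem~\ref{local} and the inequality $\sigma>\beta$ give
$\|Z_{K,p}\|\ll p^{-\theta v_p(D_K)}$. The same bound holds for
$(1-x_p)Z_{K,p}$ and for the factor of $Z_K^\psi$. The product of the implied
constants over the primes dividing $D_K$ is $O(|D_K|)$.
\end{proof}

\subsection{Summing over the algebras}

\begin{proof}[Proof of Theorem~\ref{main}]
The partial sums of the coefficients of $\zeta(k_0s-rd)$ satisfy
$$\sum_{j^{k_0}\le y}j^{rd}=\frac{y^\alpha}{rd+1}+O(y^\sigma)
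\qquad\text{for all }y>0.$$
Indeed, the error is $O(y^\beta)$ for $y\ge1$ and $O(y^\alpha)$ for $y<1$. Take
$y=X^{1/2}/\nu$, multiply by the coefficient $h_\nu$ of $H_K$, and sum over
$\nu$. We find that the number of orders in $K$ with $|\disc\Lambda|\le X$ is
$$\frac{H_K(\alpha)}{rd+1}X^{\alpha/2}+O\big(\|H_K\|\,X^{\sigma/2}\big).$$
At most $\|Z_K^\psi\|X^{\sigma/2}$ of these orders are stable under $\psi$.

The isomorphism classes of orders in $K$ are the orbits of $\Aut K$. At
$s=\alpha$ we have $x_p=p^{-1}$, so that $H_K(\alpha)=(rd+1)|\Aut K|\,C_K$. By
the orbit-counting lemma and Lemma~\ref{norms},
\begin{equation}\label{uniform}
N_{\{K\}}(X)=C_KX^{\alpha/2}+O\big(|D_K|^{1-\theta}X^{\sigma/2}\big),
\qquad C_K\ll|D_K|^{1-\theta}.
\end{equation}
The product defining $C_K$ converges absolutely and has positive factors, so
$C_K>0$. By \eqref{fields} we may sum \eqref{uniform} over $K\in\cK$. This
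proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
By Theorem~\ref{main}, the orders in a set $\cK$ of fields have density
proportional to $\sum_{K\in\cK}C_K$. Each term is positive, and \eqref{uniform}
and \eqref{fields} give
$$\sum_{|D_K|>Y}C_K\ll Y^{-n/10^5}\sum_K|D_K|^{1-\theta+n/10^5}\ll Y^{-n/10^5}.
\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
An order of discriminant $D$ is maximal at all primes not dividing $D$. By
Theorem~\ref{local}, the number of such orders in $K$ is at most
$$\prod_{p\mid D}C\,(1+v_p(D))^C\,p^{\beta v_p(D)/2-\theta v_p(D_K)}
\ll_\epsilon|D|^{\beta/2+\epsilon}|D_K|^{-\theta}.$$
Now sum over $K$ using \eqref{fields}. Conversely, $\Z^n$ has at least $p^{rd}$
subrings of index $p^{k_0}$ whose completion at $p$ is special. They have
discriminant $D=p^{2k_0}$, and they fall into at least $D^{\beta/2}/n!$
isomorphism classes.
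\end{proof}

\begin{thebibliography}{99}

\bibitem{AKKM} S.~Atanasov, N.~Kaplan, B.~Krakoff and J.~H. Menzel,
\emph{Counting finite index subrings of $\Z^n$}, Acta Arith. \textbf{197}
(2021), 221--246.

\bibitem{Bh4} M.~Bhargava, \emph{The density of discriminants of quartic rings
and fields}, Ann. of Math. \textbf{162} (2005), 1031--1063.

\bibitem{Bh5} M.~Bhargava, \emph{The density of discriminants of quintic rings
and fields}, Ann. of Math. \textbf{172} (2010), 1559--1591.

\bibitem{BS} A.~Blas Pereda and D.~Sulca, \emph{Counting subalgebras of
$\mathfrak o^n$}, arXiv:2603.17286.

\bibitem{Br} J.~F. Brakenhoff, \emph{Counting problems for number rings}, PhD
thesis, Leiden University, 2009.

\bibitem{CVZ} C.~Chekuri, J.~Vondr\'ak and R.~Zenklusen, \emph{Submodular
function maximization via the multilinear relaxation and contention resolution
schemes}, SIAM J. Comput. \textbf{43} (2014), 1831--1879.

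\bibitem{DW} B.~Datskovsky and D.~J. Wright, \emph{Density of discriminants of
cubic extensions}, J. Reine Angew. Math. \textbf{386} (1988), 116--138.

\bibitem{DH} H.~Davenport and H.~Heilbronn, \emph{On the density of
discriminants of cubic fields. II}, Proc. Roy. Soc. London Ser. A \textbf{322}
(1971), 405--420.

\bibitem{EV} J.~S. Ellenberg and A.~Venkatesh, \emph{The number of extensions
of a number field with fixed degree and bounded discriminant}, Ann. of Math.
\textbf{163} (2006), 723--741.

\bibitem{FMV} U.~Feige, V.~S. Mirrokni and J.~Vondr\'ak, \emph{Maximizing
non-monotone submodular functions}, SIAM J. Comput. \textbf{40} (2011),
1133--1153.

\bibitem{GSS} F.~J. Grunewald, D.~Segal and G.~C. Smith, \emph{Subgroups of
finite index in nilpotent groups}, Invent. Math. \textbf{93} (1988), 185--223.

\bibitem{Ish} K.~Isham, \emph{Lower bounds for the number of subrings in
$\Z^n$}, J. Number Theory \textbf{234} (2022), 363--390.

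\bibitem{KMT} N.~Kaplan, J.~Marcinek and R.~Takloo-Bighash, \emph{Distribution
of orders in number fields}, Res. Math. Sci. \textbf{2} (2015), Art.~6.

\bibitem{KV} B.~Klopsch and C.~Voll, \emph{Zeta functions of three-dimensional
$p$-adic Lie algebras}, Math. Z. \textbf{263} (2009), 195--210.

\bibitem{LOT} R.~J. Lemke Oliver and F.~Thorne, \emph{Upper bounds on number
fields of given degree and bounded discriminant}, Duke Math. J. \textbf{171}
(2022), 3077--3087.

\bibitem{Nak} J.~Nakagawa, \emph{Orders of a quartic field}, Mem. Amer. Math.
Soc. \textbf{122} (1996), no.~583.

\bibitem{Sch} W.~M. Schmidt, \emph{Number fields of given degree and bounded
discriminant}, Ast\'erisque \textbf{228} (1995), 189--195.

\bibitem{Sulca} D.~Sulca, \emph{On the degree of polynomial subgroup growth of
nilpotent groups}, Math. Z. \textbf{303} (2023).

\bibitem{Th} R.~C. Thompson, \emph{Interlacing inequalities for invariant
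factors}, Linear Algebra Appl. \textbf{24} (1979), 1--31.

\end{thebibliography}

\end{document}
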